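\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\A{\mathcal{A}}
\def\L{\mathcal{L}}
\def\I{\mathcal{I}}
\def\F{\mathcal{F}}
\def\RR{\mathcal{R}}
\def\R{\mathbb{R}}
\def\ep{\epsilon}
\def\al{\alpha}
\def\reg{\operatorname{reg}}
\def\id{\mathrm{id}}
\def\gen{\mathsf{g}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Smooth classification of generalized interval exchange maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be a typical interval exchange map of any genus. We classify up to $C^r$ conjugacy, for $r=2,3,\dots,\infty$, the $C^\infty$ generalized interval exchange maps that are $C^1$ conjugate to $T$. The regularity of the conjugacy between two of them is either infinite or lies in a discrete set built from the Kontsevich--Zorich exponents. Each point of this set carries a finite dimensional invariant. These invariants are complete, and they can be prescribed freely. In genus two we obtain the optimal exponents in the rigidity theorem of Ghazouani and Ulcigrai.

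The proof is based on an asymptotic expansion for the difference between the Rauzy--Veech renormalizations of two nonlinear maps.
\end{abstract}

\tableofcontents

\section{Introduction and results}

Suppose that two piecewise smooth dynamical systems are $C^1$ conjugate. How smooth is the conjugacy really, and which invariants keep it from being smoother? For $C^\infty$ diffeomorphisms of the circle with Diophantine rotation number there are no such invariants \cite{He,Yo1}. For maps with singularities the rigidity theorems, such as those of Cunha and Smania \cite{CS2}, typically give a $C^1$ conjugacy, or a $C^{1+\al}$ one with an unspecified $\al$. We answer both questions for the generalized interval exchange maps, of any genus, that are $C^1$ conjugate to a typical standard one.

Fix an alphabet $\A$ with $d\geq2$ letters. A \emph{generalized interval exchange map} (g.i.e.m.) $f$ of $I=[0,1]$ is given by two partitions of $I$ into intervals $I_\al(f)$ and $f(I_\al(f))$, $\al\in\A$, and by increasing diffeomorphisms between their closures, the \emph{branches}. In this article all branches are $C^\infty$. The orders of the two partitions form the combinatorial data $\pi$, which we take irreducible. The map is \emph{standard} if its branches are translations. The suspension of a standard map is a surface of genus $\gen$ with $s$ marked points, and $d=2\gen+s-1$. Piecewise smooth homeomorphisms of the circle have genus one.

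Conjugacies are increasing homeomorphisms of $I$ that respect the labelled partitions. For a minimal standard map $T$, let $\L(T)$ be the set of g.i.e.m. that are conjugate to $T$ by a $C^1$ diffeomorphism. For $f,g\in\L(T)$ there is exactly one conjugacy $h_{f,g}$ from $f$ to $g$. Its \emph{regularity} is
$$\reg(f,g)=\sup\{\rho\geq1:\ h_{f,g}\in C^\rho\}\in[1,\infty].$$
This quantity is symmetric, and $\reg(f,g')\geq\min\{\reg(f,g),\reg(g,g')\}$.

Let $1=\theta_1>\theta_2\geq\dots\geq\theta_\gen>0$ be the normalized positive Lyapunov exponents of the Kontsevich--Zorich cocycle on the Rauzy class of $\pi$. Put
$$\Sigma=\{2,3,4,\dots\}\ \cup\ \{j+\theta_i,\ j+1-\theta_i:\ j\geq1,\ 2\leq i\leq\gen\}.$$
Give each integer in $\Sigma$ the multiplicity $\mu=s$. Give every other $\sigma\in\Sigma$ the multiplicity $\mu(\sigma)$ with which it occurs in the second list.

We write $R^nf$ for the rescaled first return maps given by an acceleration of the Rauzy--Veech induction, and $I^n$ for the induction intervals of $T$. The distance $\operatorname{dist}_k$ compares the lengths of the intervals and the $C^k$ norms of the logarithmic derivatives. Both are defined in Section \ref{cocycle}. The next five theorems hold \emph{for every irreducible $\pi$ and Lebesgue almost every standard map $T$ with data $\pi$}.

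\begin{maintheorem}[Universality]\label{t1}
For $f,g\in\L(T)$ the limit
$$\tau=\lim_{n\to\infty}\frac{\log\operatorname{dist}_k(R^nf,R^ng)}{\log|I^n|}$$
exists and does not depend on $k\geq0$. Moreover $1+\tau\in\Sigma\cup\{\infty\}$.
\end{maintheorem}

\begin{maintheorem}[Regularity]\label{t2}
For $f,g\in\L(T)$ we have $\reg(f,g)\in\Sigma\cup\{\infty\}$. If $\reg(f,g)$ is an integer $r$, then $h_{f,g}$ is not $C^r$. For each $f$, every point of $\Sigma$ equals $\reg(f,g)$ for some $g\in\L(T)$.
\end{maintheorem}

\begin{maintheorem}[Rigidity]\label{t3}
For each $\sigma\in\Sigma$ there are a vector space $E_\sigma$ of dimension $\mu(\sigma)$ and a function $\I_\sigma(f,g)\in E_\sigma$, defined on the pairs in $\L(T)$ with $\reg(f,g)\geq\sigma$, such that
\begin{itemize}
\item[(i)] $\I_\sigma(f,g')=\I_\sigma(f,g)+\I_\sigma(g,g')$;
\item[(ii)] $\I_\sigma(f,g)=0$ if and only if $\reg(f,g)>\sigma$;
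\item[(iii)] for every $f$ the map $g\mapsto\I_\sigma(f,g)$ is onto $E_\sigma$.
\end{itemize}
\end{maintheorem}

\begin{maintheorem}[Classification]\label{t4}
There is a surjective map $f\mapsto(\I_\sigma(f))_\sigma$ from $\L(T)$ to $\prod_{\sigma\in\Sigma}E_\sigma$ such that
$$\reg(f,g)=\inf\{\sigma\in\Sigma:\ \I_\sigma(f)\neq\I_\sigma(g)\}.$$
In particular, for an integer $r\geq2$ the $C^r$ conjugacy classes in $\L(T)$ are parametrized by $(r-1)(2\gen-2+s)$ free real numbers. The $C^\infty$ classes are parametrized by arbitrary real sequences.
\end{maintheorem}

The invariants at the integers come from the marked points. Going around a marked point, one meets a cyclic sequence of endpoints. The corresponding composition of jets of branches and inverse branches is a jet at $0$, defined up to conjugation \cite[Section 4]{MMY}. We call it the \emph{holonomy} at that point. The logarithms of the first derivatives of these jets form the \emph{boundary} of $f$, which records the breaks in the case of the circle. The holonomy of $f$ is \emph{trivial} if all these jets are the identity to infinite order.

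\begin{maintheorem}[Holonomy]\label{t5}
Let $f\in\L(T)$ have trivial holonomy. As $g$ ranges over the maps in $\L(T)$ with trivial holonomy, $\reg(f,g)$ takes exactly the values in $(\Sigma\setminus\mathbb Z)\cup\{\infty\}$.
\end{maintheorem}

Ghazouani and Ulcigrai proved that, for $d=4,5$ and almost every $T$, each g.i.e.m. with zero boundary that is topologically conjugate to $T$ is $C^1$ conjugate to $T$ \cite[Theorem B]{GU1}. In genus two, $\theta_2=1/3$ if the surface has one cone point and $\theta_2=1/2$ if it has two \cite{Ba}. Theorems \ref{t2} and \ref{t5} therefore give the following.

\begin{cor}
Let $d\in\{4,5\}$ and $\gen=2$. For almost every $T$, let $f$ and $g$ have zero boundary and be topologically conjugate to $T$. Then $\reg(f,g)\geq4/3$ in the case of one cone point, and $\reg(f,g)\geq3/2$ in the case of two. Both bounds are attained with $g=T$. If there are two cone points and both maps have trivial holonomy, then
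$$\reg(f,g)\in\{3/2,\ 5/2,\ 7/2,\ \dots,\ \infty\}.$$
\end{cor}

The last case includes the Poincar\'e maps of $C^\infty$ minimal foliations with Morse saddles, since a local first integral gives one transverse coordinate all around a saddle.

The closest earlier results are the following. For genus one and zero mean nonlinearity, $C^1$ rigidity was proved in \cite{CS1,CS2} for bounded combinatorics and in \cite{BT} for typical combinatorics. Marmi, Moussa and Yoccoz \cite{MMY} described the local $C^r$ class of $T$ itself, for integers $r\geq2$. Local $C^1$ or $C^{1+\al}$ classes were described for periodic combinatorics in \cite{Gh}, and for analytic maps of bounded type in \cite{GGY}. In \cite{GU2} exponential convergence of renormalization was shown to give a $C^{1+\al}$ conjugacy for some $\al>0$. Exact H\"older exponents are known for affine maps with self-similar combinatorics \cite{BFKT}. The numbers $j\pm\theta_i$ are familiar from the linear cohomological equation \cite{Fo2,FGL,FK}. Our theorems show that they govern the nonlinear problem exactly, for arbitrary pairs of maps and with no smallness assumption.

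Proposition \ref{conv} follows the scheme of \cite{CS1,CS2,GU1} and is essentially known. Proposition \ref{real} adapts Perron's method to an operator that loses a derivative; see \cite{MP} for another treatment of this difficulty.

\begin{rem}
We do not address whether a topological conjugacy is $C^1$, and maps with nonzero boundary do not belong to $\L(T)$. When $\sigma=\reg(f,g)$ is not an integer, we do not decide whether $h_{f,g}\in C^\sigma$. The functions of Theorem \ref{t3} are canonical, but the coordinates of Theorem \ref{t4} depend on a choice of base points.
\end{rem}

\section{Rauzy--Veech cocycle}\label{cocycle}

We refer to \cite{Yo2} for background. The constants $C,c>0$ may depend on the maps involved and on the number of derivatives, but never on $n$.

\subsection{An acceleration of the induction}

A step of the induction compares the last intervals of the two partitions and deletes the shorter one. It then takes the first return map $\hat f$ to the remaining interval $\hat I$. The sequence of outcomes is a path in the Rauzy diagram, the \emph{combinatorics} of $f$.

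\begin{lemma}\label{step}
\begin{itemize}
\item[(a)] There is a branch $F$ of $f$ or of $f^{-1}$ whose closed domain $D$ satisfies $I=\hat I\cup D$ and $F(D)\subset\hat I$. The interval $D\cap\hat I$ is the domain or the image of a branch of $\hat f$.
\item[(b)] Every g.i.e.m. with the combinatorial data of $\hat T$ equals $\hat f$, up to scale, for some $f$ whose first step is that of $T$.
\item[(c)] If $f$ and $g$ have the same first step, each conjugacy from $\hat f$ to $\hat g$ extends uniquely to one from $f$ to $g$. The extension of a $C^\rho$ diffeomorphism is a $C^\rho$ diffeomorphism.
\end{itemize}
\end{lemma}

\begin{proof}
Passing to inverses if necessary, assume that the last domain interval $I_\al$ is longer than the last image interval $f(I_\beta)$. Then (a) holds with $F=f|_{I_\al}$.

For (b), note that the images of the branches $\al$ and $\beta$ of the given map are adjacent. Extend the branch $\al$ to the right as a $C^\infty$ diffeomorphism $F$ onto their union, and compose the branch $\beta$ with $F^{-1}$.

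For (c), let $G$ be the corresponding branch of $g$. The extension of $h$ is $G^{-1}\circ h\circ F$ on $D$. This agrees with $h$ on the nondegenerate interval $D\cap\hat I$.
\end{proof}

Choose a loop $\mathsf p$ in the Rauzy diagram that has a positive matrix and does not overlap itself. Let $\mathcal D$ be the set of standard maps whose combinatorics begins with $\mathsf p$. The first return of the normalized induction to $\mathcal D$ preserves an ergodic probability equivalent to Lebesgue measure, and the logarithm of the norm of its matrix is integrable \cite{Ve,Zo,AGY}. Almost every $T$ reaches $\mathcal D$. By Lemma \ref{step} we may assume that $T\in\mathcal D$.

Let $f$ have the combinatorics of $T$. At the $n$-th return we obtain a first return map $f_n$ to an interval $I^n(f)$ with left endpoint $0$. Its rescaling to $[0,1]$ is $R^nf$. Put
$$T_n=R^nT,\qquad I^n=I^n(T),\qquad \ep_n=|I^n|,\qquad \kappa_n=\ep_{n+1}/\ep_n.$$
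Let $(\Theta_n)_{\beta\al}$ be the number of times the branch $\beta$ of $f_{n+1}$ uses the branch $\al$ of $f_n$. Let $M_n$ be the sum of the entries of $\Theta_n$, and put $\Theta_{l,n}=\Theta_{n-1}\cdots\Theta_l$.

Every return path begins with $\mathsf p$. Hence the lengths of the intervals of $T_n$ are bounded below, the entries of any one row of $\Theta_n$ are comparable, and
\begin{equation}\label{basic}
\kappa_n\leq\tfrac12,\qquad \|\Theta_{l,n}\|\asymp\ep_l/\ep_n .
\end{equation}
By the ergodic theorem, $\log M_n=o(n)$ and $\frac1n\log\ep_n$ has a negative limit. We write
$$a_n\lesssim b_n\quad\text{if}\quad a_n\leq C_\eta\,\ep_n^{-\eta}\,b_n\ \text{ for every }\eta>0 .$$
Thus $M_n\lesssim1$ and $\ep_n\lesssim\ep_{n+1}$.

\subsection{Lyapunov orders}

Let $A_n=A(T_n)$ be a cocycle of invertible matrices with $\log\|A^{\pm1}\|$ integrable. Put $A_{l,n}=A_{n-1}\cdots A_l$ and $A_{n,l}=A_{l,n}^{-1}$. A vector $v$ has \emph{order} $\tau$ if $\log|A_{0,n}v|/\log\ep_n\to\tau$. Let $V_\tau$ and $V_{>\tau}$ be the spaces of vectors of order $\geq\tau$ and $>\tau$. The \emph{multiplicity} of $\tau$ is $\dim V_\tau/V_{>\tau}$.

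By Oseledets' theorem, for almost every $T$ there is an equivariant splitting according to the order. Its projections $\Pi^\tau_l$ satisfy
\begin{equation}\label{osel}
\|A_{l,n}\Pi^\tau_l\|\leq C_\eta(\ep_l\ep_n)^{-\eta}(\ep_n/\ep_l)^\tau\qquad(l,n\geq0,\ \eta>0).
\end{equation}
Multiplicities add over an invariant subbundle and its quotient.

The orders of $\Theta$ are $\pm\theta_1,\dots,\pm\theta_\gen$ and $0$, the last with multiplicity $s-1$. Let $\Omega$ be the antisymmetric matrix that sends the lengths of a standard map to its translations. The space $\operatorname{Im}\Omega$ is invariant, and the orders on it are the $\pm\theta_i$. They are nonzero by Forni's theorem \cite{Fo1}.

\begin{lemma}\label{green}
If $|b_n|\lesssim\ep_n^\gamma$, then
$$(\mathcal G_\gamma b)_n=\sum_{\tau\geq\gamma}\sum_{l<n}A_{l+1,n}\Pi^\tau_{l+1}b_l-\sum_{\tau<\gamma}\sum_{l\geq n}A_{l+1,n}\Pi^\tau_{l+1}b_l$$
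solves $y_{n+1}=A_ny_n+b_n$, and $|(\mathcal G_\gamma b)_n|\lesssim\ep_n^\gamma$. We also have
$$|(\mathcal G_\gamma b)_n|\leq C_\eta\,\ep_n^{\gamma-\eta}\sup_l\ep_l^{-\gamma}|b_l| .$$
Every solution has the form $A_{0,n}v+(\mathcal G_\gamma b)_n$.
\end{lemma}

\begin{proof}
Insert \eqref{osel} and sum the geometric series.
\end{proof}

\begin{lemma}\label{atk}
Fix $\tau$. For almost every $T$, if $|A_{0,n}v|=o(\ep_n^\tau)$ then $v\in V_{>\tau}$.
\end{lemma}

\begin{proof}
These vectors form a measurable invariant bundle $U$ with $V_{>\tau}\subset U\subset V_\tau$. Suppose that $U\neq V_{>\tau}$. Then the Jacobian of $\ep_n^{-\tau}A_{0,n}$ on $U/V_{>\tau}$ tends to $0$ almost surely. Its logarithm is a Birkhoff sum of an integrable function. This function has mean zero, because $\tau$ is the only order on $V_\tau/V_{>\tau}$. Such sums are recurrent \cite{At}, a contradiction.
\end{proof}

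\subsection{The renormalization operator}

Let $f$ be a g.i.e.m. with the combinatorial data of $T_n$. Put $\xi_\al=|I_\al(f)|-|I_\al(T_n)|$. Let $Z_\xi$ be the homeomorphism that sends each $I_\al(T_n)$ affinely onto $I_\al(f)$. Write
$$\log Df\circ Z_\xi=\phi+c,\qquad \int_0^1\phi=0,\quad c\in\R .$$
We call $x=(\xi,\phi)$ the \emph{coordinates} of $f$. They determine $f$, because $c=c(x)=-\log\int e^\phi DZ_\xi$. Note that $c(0)=0$ and $Dc(0)=0$.

Put $\|x\|_k=|\xi|+\|\phi\|_{C^k}$, where norms of functions are taken on each interval separately. We write $x_n(f)$ for the coordinates of $R^nf$, and set
$$\operatorname{dist}_k(R^nf,R^ng)=\|x_n(f)-x_n(g)\|_k .$$
Let $\RR_n$ be the passage from level $n$ to level $n+1$ in coordinates, so that $\RR_n0=0$.

Fix $m\geq2$. Let $\F_n$ be the space of $x$ for which $\phi$ is piecewise polynomial of degree $<m$. Define $Px=(\xi,p)\in\F_n$ by requiring $D^j(\phi-p)$ to have mean zero on each interval for $0\leq j<m$. Let $[x]_j\in\R^\A$ be the vector of the suprema of $|D^j\phi|$ on the intervals. Then $x$ is determined by $Px$ and $D^m\phi$, and
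$$\|x-Px\|_m\leq C\,|[x]_m| .$$

\begin{pro}\label{oper}
There are numbers $K_n\leq CM_n^C$ and linear maps $A_n:\F_n\to\F_{n+1}$ with the following property. If $\|x\|_{m+1},\|x'\|_{m+1}\leq t\leq1/K_n$, then $\RR_nx$ and $\RR_nx'$ are defined, and with $\delta=x-x'$ we have
\begin{align}
[\RR_nx]_{m+1}&\leq\kappa_n^{m+1}\Theta_n[x]_{m+1}+K_nt^2,\label{ea}\\
[\RR_nx-\RR_nx']_m&\leq\kappa_n^m\Theta_n[\delta]_m+K_nt\|\delta\|_m,\label{eb}\\
|P\RR_nx-P\RR_nx'-A_nP\delta|&\leq K_n|[\delta]_m|+K_nt\|\delta\|_m.\label{ec}
\end{align}
The first two inequalities are meant componentwise.
\end{pro}

\begin{proof}
Let $K$ denote varying quantities bounded by $CM_n^C$. Extend $\phi$ beyond each interval by a fixed linear extension operator. The extended branches given by $x$ and $x'$ are $Ct$-close to translations in $C^{m+2}$, and they differ by at most $C\|\delta\|_m$ in $C^{m+1}$.

Consider a composition of at most $M_n^2$ branches and inverse branches along an itinerary of $T_n$. Each factor increases the previous errors by a factor at most $1+Kt$. So, if $K_n$ is large enough, the composition is $Kt$-close to a translation in $C^{m+1}$. Its versions for $x$ and $x'$ differ by at most $K\|\delta\|_m$ in $C^m$.

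There are at most $M_n$ elementary steps between the two levels. Every endpoint that they create is the image of an original endpoint under such a composition. For $T_n$ each comparison is decided with margin at least $c\kappa_n\geq1/K$. Hence $x$ and $x'$ follow the path of $T_n$.

Write $\RR_nx=(\tilde\xi,\tilde\phi)$. On $I_\beta(T_{n+1})$ the chain rule gives, up to the global constant fixed by $\int\tilde\phi=0$,
$$\tilde\phi=\sum_{j<q_\beta}\big(\phi\circ G_{\beta,j}+c(x)\big).$$
Here $q_\beta$ is the return time, and $G_{\beta,j}$ is the $j$-th iterate read in the affine charts of the two levels. Exactly $(\Theta_n)_{\beta\al}$ of the maps $G_{\beta,j}$ take values in $I_\al(T_n)$. Let $G$, $G'$, $G^0$ be one of these maps for $x$, $x'$, $0$. Then $G^0$ is affine with slope $\kappa_n$, and
$$\|G-G^0\|_{C^{m+1}}\leq Kt,\qquad\|G-G'\|_{C^m}\leq K\|\delta\|_m .$$

Differentiating $\phi\circ G$ a total of $m+1$ times gives \eqref{ea}. Next,
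$$\phi\circ G-\phi'\circ G'=(\phi-\phi')\circ G+O(Kt\|\delta\|_m)\quad\text{in }C^m,$$
which gives \eqref{eb}. In $C^{m-1}$ we may also replace $G$ by $G^0$ on the right, with the same error. Moreover $c(x)-c(x')=O(t\|\delta\|_0)$. Thus, with $S_n\phi=\sum_j\phi\circ G^0_{\beta,j}$,
$$\tilde\phi-\tilde\phi'=S_n(\phi-\phi')+O(Kt\|\delta\|_m)\quad\text{in }C^{m-1}.$$

Finally, consider the derivative of a new endpoint with respect to $x$ in a direction $v$. It is a sum of at most $K$ terms, each the variation of a branch or endpoint times the derivative of a partial composition. Each term is $O(\|v\|_0)$, and differs from its value at $x=0$ by $O(Kt\|v\|_1)$. Therefore
$$\tilde\xi-\tilde\xi'=L_n\delta+O(Kt\|\delta\|_m),$$
where $L_n$ is linear and $|L_nv|\leq K\|v\|_0$. The map $x\mapsto(L_nx,S_n\phi)$ sends $\F_n$ to $\F_{n+1}$. Let $A_n$ be its restriction. Writing $\delta=P\delta+(\delta-P\delta)$ gives \eqref{ec}.
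\end{proof}

\subsection{The polynomial cocycle}

From now on $A_n$ is the cocycle of Proposition \ref{oper}. Put $\mu=0$ outside $\Sigma$.

\begin{pro}\label{spec}
The functions $\log\|A^{\pm1}\|$ are integrable. If $0<\tau<m-1$, the multiplicity of the order $\tau$ is $\mu(1+\tau)$ when $\tau\notin\mathbb Z$, and $s+1$ when $\tau\in\mathbb Z$.
\end{pro}

\begin{proof}
The cocycle is block triangular with respect to the degree of $\phi$. We list the diagonal blocks, letting $\theta$ run over the $d$ orders of $\Theta$.
\begin{itemize}
\item On $\{\phi=0\}$ it is $\kappa_n^{-1}\,{}^t\Theta_n^{-1}$ modulo the length vector. The orders are $\theta-1<0$, with $\theta\neq1$.
\item In degree $0$ it is $\Theta_n$ on the vectors of mean zero. The orders are $-\theta$, with $\theta\neq1$.
\item On the leading coefficients of degree $j\geq1$ it is $\kappa_n^j\Theta_n$. The orders are $j-\theta$.
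\end{itemize}
Since $\det\Theta_n=1$, both $A_n$ and its inverse are bounded by $CM_n^C$. The multiplicity of $\tau$ is the number of solutions of $j-\theta=\tau$ with $j\geq0$. For an integer $\tau$ these are given by $\theta=0$, counted $s-1$ times, and by $\theta=\pm1$.
\end{proof}

The cocycles for different $m$ extend one another. By the proposition, the space
$$W_\tau=V_\tau/V_{>\tau}$$
does not depend on $m>\tau+1$. We take $T$ in the full measure set on which \eqref{osel} holds for all $m$, and Lemma \ref{atk} holds for all $m$ and all integers $\tau$.

For an integer $r\geq2$, let $\mathbf e^r_n$ be the derivative at $t=0$ of the coordinates of $\psi_tT_n\psi_t^{-1}$, where $\psi_t(z)=z+t(z^r-z)$. Its second component is $r\big((T_nz)^{r-1}-z^{r-1}\big)$. So $\mathbf e^r_n$ is polynomial, and $|\mathbf e_n^r|\asymp1$. Since
$$\psi_t(\kappa z)/\psi_t(\kappa)=z+t\kappa^{r-1}(z^r-z)+O(t^2),$$
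we have $A_{0,n}\mathbf e^r_0=\ep_n^{r-1}\mathbf e^r_n$. Thus $\mathbf e_0^r$ has order $r-1$. For $\sigma\in\Sigma$ define
$$E_\sigma=W_{\sigma-1}\quad(\sigma\notin\mathbb Z),\qquad E_\sigma=W_{\sigma-1}/\R\mathbf e_0^\sigma\quad(\sigma\in\mathbb Z).$$
In both cases $\dim E_\sigma=\mu(\sigma)$.

\section{Proof of Theorem \ref{t1}}

Every point of $I^l(f)$ enters $I^{l+1}(f)$ after at most $M_l$ iterates of $f_l$. So for $f\in\L(T)$ and every continuous function $u$ on $I$,
\begin{equation}\label{osc}
\sup_{I^n(f)}|u-u(0)|\leq\sum_{l\geq n}M_l\sup_{I^l(f)}|u\circ f_l-u| .
\end{equation}

\begin{pro}\label{conv}
If $f\in\L(T)$, there is $a\in(0,1)$ such that $\|x_n(f)\|_k\leq C_k\ep_n^a$ for every $k$, and the oscillation of $\log Dh_{T,f}$ on $I^n$ is $O(\ep_n^a)$. Conversely, if $f$ has the combinatorics of $T$ and $\|x_n(f)\|_0$ decays exponentially, then $f\in\L(T)$.
\end{pro}

\begin{proof}
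Put $h=h_{T,f}$ and $u=\log Dh$. Since $\log Df^j\circ h=u\circ T^j-u$, the derivatives of all iterates of $f$ are bounded above and below. The return times to $I^n$ are $O(1/\ep_n)$.

\emph{Higher derivatives.} Let $F_j$ be $f^j$ on a branch domain of $f_n$, with $j$ at most the return time. Magnify its source and target by $1/|I^n(f)|$. Then $\log DF_j$ is a sum of $O(1/\ep_n)$ terms $\log Df\circ f^i$. If the $F_i$ are bounded in $C^k$, $k\geq1$, the $k$-th derivative of each term is $O(\ep_n)$. So the $F_j$ are bounded in $C^{k+1}$. By induction, $\|x_n(f)\|_k\leq C_k$ for all $k$. Likewise the Schwarzian derivative of $R^nf$ is a sum of $O(1/\ep_n)$ terms of size $O(\ep_n^2)$. Hence it is $O(\ep_n)$.

\emph{Nonlinearity.} Let $\mathcal N_n=D\log DR^nf$, and let $\nu^n_\al$ be its integral over the branch domain $\al$. By the chain rule, $\sum_\al\nu_\al^n$ does not depend on $n$. This sum vanishes, because $DR^nf\to1$ uniformly by the continuity of $u$.

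The function $Y=(DR^nf)^{-1/2}$ satisfies $Y\asymp1$ and $\mathcal N_n=-2Y'/Y$. The bound on the Schwarzian derivative gives $Y''=O(\ep_n)$. So on the branch domain $\al$ we have
$$\mathcal N_n=\nu^n_\al\,\varrho_\al+O(\ep_n),$$
where $\varrho_\al\asymp1$ is the probability density proportional to $1/Y$.

Now $\nu^{n+1}_\beta$ is the integral of $\mathcal N_n$ over the floors of the tower $\beta$ of the next level. Let $p_{\al\beta}$ be the $\varrho_\al$-measure of these floors. Then $p$ is a stochastic matrix, and
$$\nu_\beta^{n+1}=\sum_\al\nu^n_\al p_{\al\beta}+O(\ep_n),\qquad p_{\al\beta}\asymp\kappa_n(\Theta_n)_{\beta\al}.$$
Hence $p_{\al\beta}\geq c\,p_{\al'\beta}$ for all letters. So $p$ contracts the vectors of zero sum uniformly in the $\ell^1$ norm. It follows that $\nu^n$ and $\sup|\mathcal N_n|$ decay exponentially.

\emph{Slopes.} Let $\iota_\al$ be the increment of $u$ along the domain of the branch $\al$ of the first return of $T$ to $I^n$. The increment along its image is $\iota_\al+\nu^n_\al$. Summing the increments from $0$ to the two left endpoints, we find that $\log DR^nf$ equals $(\Omega\iota)_\al+O(|\nu^n|)$ at the left endpoint of the branch $\al$.

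So $\log DR^nf$ is exponentially close to a bounded vector $\omega^n=\Omega\iota\in\operatorname{Im}\Omega$, and $\omega^{n+1}-\Theta_n\omega^n$ decays exponentially. By Lemma \ref{green}, $\omega^n$ is exponentially close to an orbit of $\Theta$ in $\operatorname{Im}\Omega$. This orbit is bounded and $0$ is not an order there, so it decays exponentially.

\emph{Lengths.} By \eqref{osc}, the oscillation of $u$ on $I^n$ decays exponentially. Hence so does $\|x_n(f)\|_0$. The interpolation inequality $\|x\|_k\leq C\|x\|_0^{1/2}\|x\|_{2k}^{1/2}$ finishes the first part.

\emph{The converse.} An orbit segment of $f$ splits into return segments to the intervals $I^n(f)$, at most $2M_n$ for each $n$. So the functions $\log Df^j$ are uniformly bounded. The map $f$ is semiconjugate to $T$ \cite{Yo2}, and this bound excludes wandering intervals. Let $h$ be the conjugacy from $T$ to $f$.

Over a standard map without connections, a function that is continuous on each closed interval and has bounded Birkhoff sums equals $u\circ T-u$ for some continuous $u$ on $[0,1]$ \cite[Section 3]{MMY}. Apply this to $\log Df\circ h$. Then $e^{-u\circ h^{-1}}$ is an invariant density for $f$. Since $T$ is uniquely ergodic \cite{Ve}, this density is a constant multiple of $Dh^{-1}$.
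\end{proof}

For $f,g\in\L(T)$ put
$$\delta_n=\delta_n(f,g)=x_n(g)-x_n(f),$$
and let $a$ be an exponent that works for both maps. All the norms $\|\delta_n\|_k$ are bounded. So by interpolation,
\begin{equation}\label{interp}
\|\delta_n\|_0\lesssim\ep_n^\tau\quad\Longrightarrow\quad\|\delta_n\|_k\lesssim\ep_n^\tau\ \text{ for every }k .
\end{equation}

\begin{pro}\label{lead}
Suppose that $\|\delta_n\|_0\lesssim\ep_n^\tau$ with $\tau>0$, and let $m>\tau+2$. Then there is $v\in V_\tau\subset\F_0$ such that
$$\|\delta_n-A_{0,n}v\|_m\lesssim\ep_n^{\tau+a}.$$
\end{pro}

\begin{proof}
For large $n$, Proposition \ref{oper} applies with $t=C\ep_n^a$. By \eqref{interp}, $K_nt\|\delta_n\|_m\lesssim\ep_n^{\tau+a}$. Iterating \eqref{eb} and using \eqref{basic}, we get for each $\eta>0$
$$|[\delta_n]_m|\leq C_\eta\sum_{l\leq n}(\ep_n/\ep_l)^{m-1}\ep_l^{\tau+a-\eta}\leq C'_\eta\,\ep_n^{\tau+a-\eta}.$$
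Then \eqref{ec} gives $|P\delta_{n+1}-A_nP\delta_n|\lesssim\ep_n^{\tau+a}$. Apply Lemma \ref{green}.
\end{proof}

The class of $v$ in $W_\tau$ depends only on $f$ and $g$. We denote it by $w_\tau(f,g)$. Whenever the terms are defined,
\begin{equation}\label{add}
w_\tau(f,g')=w_\tau(f,g)+w_\tau(g,g').
\end{equation}
Moreover $w_\tau(f,g)=0$ if and only if $\|\delta_n\|_0\lesssim\ep_n^{\tau'}$ for some $\tau'>\tau$.

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\tau\geq a$ be the supremum of the exponents $\tau'$ with $\|\delta_n\|_0\lesssim\ep_n^{\tau'}$. If $\tau=\infty$, the claim follows from \eqref{interp}. Otherwise the supremum is attained, by the definition of $\lesssim$, and $w_\tau(f,g)\neq0$. So the vector $v$ of Proposition \ref{lead} has order exactly $\tau$, and the limit equals $\tau$ for every $k$. Proposition \ref{spec} gives $1+\tau\in\Sigma$.
\end{proof}

\section{Smoothness of the conjugacy}

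Fix $f,g\in\L(T)$. Put $H=h_{f,g}$ and $u=\log DH-\log DH(0)$. Let $H_n$ be the conjugacy from $R^nf$ to $R^ng$, and let $u_n(z)=u(|I^n(f)|z)$. Then $DH_n=e^{u_n}/\int_0^1e^{u_n}$.

\subsection{Cohomological equation}

On each branch of $f_n$ we have
\begin{equation}\label{coh}
u\circ f_n-u=\log Dg_n\circ H-\log Df_n=:\chi_n .
\end{equation}
Let $\bar\chi_n$ be $\chi_n$ rescaled to $[0,1]$. Let $(\phi_f,c_f,Z_f)$ and $(\phi_g,c_g,Z_g)$ be the data of $R^nf$ and $R^ng$. Then
\begin{equation}\label{chi}
\bar\chi_n=(\phi_g-\phi_f+c_g-c_f)\circ Z_f^{-1}+\big(\phi_g\circ Z_g^{-1}\circ H_n-\phi_g\circ Z_f^{-1}\big).
\end{equation}

The next lemma lets us carry any short interval, without cutting it, to a neighbourhood of $0$.

\begin{lemma}\label{move}
There is $c>0$ with the following property. Let $n<N$, and let $J\subset I^n(f)$ be an interval with $|J|\leq c\ep_N$. Then $J$ is mapped into $I^N(f)$ by a composition $G$ of branches of $f_l^{\pm1}$. The levels $l=n,\dots,N-1$ occur in increasing order, each at most $M_l^2$ times. An initial part $G'$ of $G$ that uses only levels $\leq l$ satisfies
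$$|D^jG'|\leq C_j\,\ep_l^{1-j}\qquad(j\geq1).$$
\end{lemma}

\begin{proof}
Go through the elementary steps from level $n$ to level $N$. All branch domains and images that appear have length at least $c'\ep_N$. All images of $J$ under iterates have length at most $C|J|$. Take $c<c'/C$. At each step the current image of $J$ lies in $\hat I$ or in the interval $D$ of Lemma \ref{step}(a). In the second case apply $F$. Between levels $l$ and $l+1$ there are at most $M_l$ steps, and each $F$ consists of at most $M_l$ branches of $f_l^{\pm1}$.

The case $j=1$ holds because $G'$ is an iterate of $f$. The function $\log DG'$ is a sum of terms $\pm\log Df_i\circ G''$. Here $G''$ is an initial part using levels $\leq i$, and there are at most $M_i^2$ terms for each $i\leq l$. By Proposition \ref{conv}, $|D^j\log Df_i|\leq C\ep_i^{a-j}$. So the bounds up to order $j$ give
$$|D^j\log DG'|\leq C\sum_{i\leq l}M_i^2\ep_i^{a-j}\leq C\ep_l^{-j}.$$
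This implies the bound of order $j+1$.
\end{proof}

\begin{pro}\label{smooth}
If $\|\delta_n\|_0\lesssim\ep_n^\tau$ with $\tau>0$, then $\reg(f,g)\geq1+\tau$, and $D^iH(0)=0$ for $2\leq i<1+\tau$.
\end{pro}

\begin{proof}
In this proof $\|\cdot\|_{(i)}$ is the $W^{i,\infty}$ norm. Suppose that $\|H_n-\id\|_{(i)}$ is bounded. Then \eqref{chi}, \eqref{interp} and Proposition \ref{conv} give, on each branch,
\begin{equation}\label{chib}
\|\bar\chi_n\|_{(i)}\lesssim\ep_n^\tau+\ep_n^a\|H_n-\id\|_{(i)} .
\end{equation}

Put $o_n=\sup|u_n|$, so that $\|H_n-\id\|_{(0)}\leq Co_n$. By \eqref{osc} and \eqref{chib}, the bound $o_n\lesssim\ep_n^\gamma$ implies $o_n\lesssim\ep_n^{\min(\tau,\gamma+a)}$. Starting from $\gamma=0$, we reach $o_n\lesssim\ep_n^\tau$ in finitely many steps.

Now let $i\geq1$, and assume inductively that $\|u_n\|_{(i-1)}\lesssim\ep_n^\tau$. Then $\|H_n-\id\|_{(i)}\lesssim\ep_n^\tau$. So by \eqref{chib},
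$$|D^j\chi_l|\lesssim\ep_l^{\tau-j}\qquad(j\leq i).$$
Let $J=[z,z+it]\subset I^n(f)$. Let $N$ be the largest integer $\geq n$ with $|J|\leq c\ep_N$, or $N=n$ if there is none. In both cases $\ep_{N+1}\leq Ct$.

By Lemma \ref{move} and \eqref{coh}, on $J$ the function $u$ is the sum of $u\circ G$ and of terms $\pm\chi_l\circ G'$. There are at most $M_l^2$ such terms for each $n\leq l<N$, and $|D^i(\chi_l\circ G')|\lesssim\ep_l^{\tau-i}$. So the $i$-th finite difference of $u$ satisfies, for every $\eta>0$,
\begin{equation}\label{fd}
|\Delta_t^iu(z)|\leq C_\eta\,\ep_{N+1}^{\tau-\eta}+C_\eta\,t^i\sum_{n\leq l<N}\ep_l^{\tau-i-\eta}.
\end{equation}

If $i<\tau$ and $\eta$ is small, the right side is at most $C_\eta t^i\ep_n^{\tau-i-\eta}$. Hence $u\in W^{i,\infty}$ and $\|u_n\|_{(i)}\lesssim\ep_n^\tau$, which continues the induction.

For the first $i\geq\tau$ take $n=0$. Since $t\leq c\ep_N$ whenever the sum is not empty, \eqref{fd} gives $|\Delta^i_tu|\leq C_\eta t^{\tau-\eta}$. By the characterization of H\"older spaces through finite differences \cite[Chapter 2]{DL}, $u\in C^{\tau'}$ for every $\tau'<\tau$.

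Finally, $o_n\lesssim\ep_n^\tau$ gives $|u(z)|\leq C_\eta z^{\tau-\eta}$. So the derivatives of $u$ of order $<\tau$ vanish at $0$.
\end{proof}

\subsection{Conjugacies}

Let $\sigma>1$. We call $(f,g)$ \emph{$\sigma$-normalized} if $\reg(f,g)\geq\sigma$ and $D^i(H-\id)(0)=0$ for all integers $i<\sigma$. Any pair with $\reg(f,g)\geq\sigma$ becomes $\sigma$-normalized when $g$ is replaced by $\psi^{-1}g\psi$, where $\psi$ is a $C^\infty$ diffeomorphism of $I$ with the appropriate jet at $0$.

\begin{lemma}\label{decay}
If $(f,g)$ is $\sigma$-normalized, then
$$\|\delta_n\|_0\lesssim\ep_n^{\sigma-1},\qquad\big||I^n(g)|-|I^n(f)|\big|\lesssim\ep_n^\sigma .$$
If in addition $\sigma$ is an integer, $H\in C^\sigma$ and $D^\sigma H(0)=0$, then $\|\delta_n\|_0=o(\ep_n^{\sigma-1})$.
\end{lemma}

\begin{proof}
The quantities $\|H_n-\id\|_{C^1}$ and $\sup|\chi_n|$ are $O(\sup|u_n|)$. The first bounds the difference of the lengths. Then \eqref{chi} bounds $\phi_g-\phi_f+c_g-c_f$, and hence $\phi_g-\phi_f$, which has mean zero. So $\|\delta_n\|_0\leq C\sup|u_n|$. All the claims now follow from Taylor's formula at $0$.
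\end{proof}

\begin{lemma}\label{change}
Let $\psi$ be a $C^\infty$ diffeomorphism of $I$.
\begin{itemize}
\item[(a)] If $\psi(z)=z+tz^r+O(z^{r+1})$ with $r\geq2$, then
$$\delta_n(g,\psi g\psi^{-1})=t\,Dh_{T,g}(0)^{r-1}A_{0,n}\mathbf e^r_0+O(\ep_n^{r-1+a})\quad\text{in }\|\cdot\|_0 .$$
\item[(b)] If $(f,g)$ is $\sigma$-normalized, then $w_{\sigma-1}(\psi f\psi^{-1},\psi g\psi^{-1})=w_{\sigma-1}(f,g)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\ell_n=|I^n(g)|$ and $\psi_n(z)=\psi(\ell_nz)/\psi(\ell_n)$. Then $R^n(\psi g\psi^{-1})=\psi_n\circ R^ng\circ\psi_n^{-1}$.

In coordinates, conjugation by a diffeomorphism $\varphi$ has the form $x\mapsto x+\Gamma(\varphi,x)$, with $\Gamma(\id,x)=0$. The map $\Gamma$ is built from compositions and inversions. Near $(\id,0)$ it is therefore $C^2$ from the norms $C^4$ and $\|\cdot\|_3$ to the norm $\|\cdot\|_0$, with bounds uniform in $n$. In particular
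\begin{equation}\label{gam}
\|\Gamma(\varphi,x)-\Gamma(\varphi',x')\|_0\leq C\|\varphi-\varphi'\|_{C^4}+C\|\varphi-\id\|_{C^4}\|x-x'\|_3 .
\end{equation}

In case (a) we have $\psi_n(z)=z+t\ell_n^{r-1}(z^r-z)+O(\ep_n^r)$ in $C^4$. So $\Gamma(\psi_n,0)=t\ell_n^{r-1}\mathbf e_n^r+O(\ep_n^r)$. By \eqref{gam}, replacing $0$ by $x_n(g)$ costs $O(\ep_n^{r-1+a})$. By Proposition \ref{conv}, $\ell_n=Dh_{T,g}(0)\ep_n(1+O(\ep_n^a))$. This proves (a).

In case (b) the maps $\psi_n$ associated with $f$ and with $g$ are $O(\ep_n)$-close to the identity. By Lemma \ref{decay} they differ by $\lesssim\ep_n^\sigma$. So by \eqref{gam} and \eqref{interp}, conjugation changes $\delta_n$ by $\lesssim\ep_n^\sigma$.
\end{proof}

Let $\sigma\in\Sigma$ and $\reg(f,g)\geq\sigma$. Choose a smooth conjugate $\tilde g$ of $g$ such that $(f,\tilde g)$ is $\sigma$-normalized, and define
$$\I_\sigma(f,g)=\text{the class of }w_{\sigma-1}(f,\tilde g)\text{ in }E_\sigma .$$
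Two choices of $\tilde g$ are conjugate by some $\psi(z)=z+O(z^r)$ with $r=\lceil\sigma\rceil$. We apply \eqref{add} and Lemma \ref{change}(a). If $\sigma<r$, the two choices give the same $w_{\sigma-1}$. If $\sigma=r$, the difference is a multiple of $\mathbf e_0^r$, and every multiple is obtained from some choice. So $\I_\sigma$ is well defined.

\begin{proof}[Proof of Theorem \ref{t3}, (i) and (ii)]
Let $\tilde g=\psi g\psi^{-1}$ be normalized with respect to $f$. Replace $g'$ by a smooth conjugate so that $(g,g')$ is $\sigma$-normalized, and put $\tilde g'=\psi g'\psi^{-1}$. Then $(f,\tilde g')$ is $\sigma$-normalized. By \eqref{add} and Lemma \ref{change}(b),
$$w_{\sigma-1}(f,\tilde g')=w_{\sigma-1}(f,\tilde g)+w_{\sigma-1}(g,g').$$
This is (i).

If $\I_\sigma(f,g)=0$, we can choose $\tilde g$ with $w_{\sigma-1}(f,\tilde g)=0$. Then Proposition \ref{smooth} gives $\reg(f,g)>\sigma$. Conversely, if $\reg(f,g)>\sigma$, we can make $(f,\tilde g)$ $\sigma'$-normalized for some $\sigma'>\sigma$. Then Lemma \ref{decay} gives $w_{\sigma-1}(f,\tilde g)=0$.
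\end{proof}

\begin{proof}[Proof of the first two claims of Theorem \ref{t2}]
Suppose that $\rho=\reg(f,g)$ is finite. By Propositions \ref{conv} and \ref{smooth}, $\rho>1$. We may assume that $(f,g)$ is $\rho$-normalized. The exponent $\tau$ of Theorem \ref{t1} is at least $\rho-1$ by Lemma \ref{decay}, and at most $\rho-1$ by Proposition \ref{smooth}. So $\rho=1+\tau\in\Sigma$.

Suppose that $\rho$ is an integer and $H\in C^\rho$. We may then also arrange that $D^\rho H(0)=0$. By Lemma \ref{decay}, the vector $v$ of Proposition \ref{lead} satisfies $|A_{0,n}v|=o(\ep_n^\tau)$. By Lemma \ref{atk} its order exceeds $\tau$. This contradicts $w_\tau(f,g)\neq0$.
\end{proof}

\section{Realization}

\begin{pro}\label{real}
Let $f\in\L(T)$, $\tau>0$ and $v\in V_\tau$. Then there is $g\in\L(T)$ with $\|\delta_n(f,g)\|_0\lesssim\ep_n^\tau$ and $w_\tau(f,g)=[v]$.
\end{pro}

\begin{proof}
Take $m>\tau+2$ with $v\in\F_0$. Put $x_n^*=x_n(f)=(\xi_n^*,\phi_n^*)$. Decrease $a$ so that $a\leq\tau/2$, and set $\eta=a/8$ and $\gamma=\tau+\eta$. We work at the levels $n\geq n_0$. The constants below do not depend on $n_0$, which will be large.

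Let $\mathcal B$ be the closed unit ball in the space of sequences $\zeta_n\in\F_n$, $n\geq n_0$, with the norm $\|\zeta\|=\sup_n\ep_n^{-\gamma}|\zeta_n|$. For $\zeta\in\mathcal B$ we define $x_n=(\xi_n,\phi_n)$ recursively. Its polynomial part is prescribed by
$$Px_n=Px_n^*+A_{0,n}v+\zeta_n .$$
Its $m$-th derivative follows the nonlinear dynamics: $D^m\phi_{n_0}=D^m\phi^*_{n_0}$, and $D^m\phi_{n+1}$ is the $m$-th derivative of the second component of $\RR_nx_n$. Every $x_n$ is $C^\infty$.

\emph{Step 1. We have $\|x_n\|_{m+1}\leq\ep_n^{6\eta}$, so the recursion is defined.} Assume this at the levels below $n$. We use \eqref{ea}, \eqref{eb} with $x'=0$, and \eqref{basic}. For $j=m$ and $j=m+1$ they give
$$|[x_n]_j|\leq C(\ep_n/\ep_{n_0})^{j-1}\ep_{n_0}^a+C\sum_{n_0\leq l<n}(\ep_n/\ep_{l+1})^{j-1}K_l\,\ep_l^{12\eta}\leq C\ep_n^a .$$
Also $|Px_n|\leq C\ep_n^a$. So $\|x_n\|_{m+1}\leq C\ep_n^{8\eta}\leq\ep_n^{6\eta}$ if $n_0$ is large. The same bound holds for $x_n^*$.

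\emph{Step 2. Differences.} Let $(x_n')$ be a second sequence of this kind, or the sequence $(x_n^*)$. Suppose that $|P(x_n-x_n')|\leq Q\ep_n^\lambda$ for all $n$, where $\lambda$ is $\tau-\eta$ or $\gamma$. We claim that
\begin{equation}\label{diff}
|[x_n-x_n']_m|\leq CQ\,\ep_n^{\lambda+5\eta}.
\end{equation}
The left side vanishes at $n_0$. If it is at most $Q\ep_l^\lambda$ at all levels $l<n$, then \eqref{eb} gives
$$|[x_n-x_n']_m|\leq CQ\sum_{n_0\leq l<n}(\ep_n/\ep_{l+1})^{m-1}K_l\,\ep_l^{\lambda+6\eta}\leq CQ\,\ep_n^{\lambda+5\eta},$$
because $m-1>\lambda+5\eta$. For large $n_0$ this is at most $Q\ep_n^\lambda$, which closes the induction.

\emph{Step 3. The fixed point.} For $n\geq n_0$ put
$$b_n(\zeta)=P\RR_nx_n-P\RR_nx_n^*-A_nP(x_n-x_n^*),$$
and put $b_n=0$ for $n<n_0$. The sequence $(x_n)$ is an orbit of renormalization exactly when $\zeta_{n+1}=A_n\zeta_n+b_n(\zeta)$ for all $n\geq n_0$.

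We apply \eqref{ec} and \eqref{diff}, first with $x'=x^*$ and $\lambda=\tau-\eta$, then with two elements of $\mathcal B$ and $\lambda=\gamma$. This gives
$$|b_n(\zeta)|\leq C\ep_n^{\gamma+2\eta},\qquad|b_n(\zeta)-b_n(\zeta')|\leq C\ep_n^{\gamma+2\eta}\|\zeta-\zeta'\| .$$
By Lemma \ref{green}, the map $\zeta\mapsto\mathcal G_{\gamma+2\eta}b(\zeta)$ has norm and Lipschitz constant at most $C\ep_{n_0}^\eta$ on $\mathcal B$. For large $n_0$ it therefore has a fixed point, which gives an orbit $(x_n)_{n\geq n_0}$.

By Lemma \ref{step}(b) there is a g.i.e.m. $g$ with the combinatorics of $T$ and $x_n(g)=x_n$ for $n\geq n_0$. By Step 1 and Proposition \ref{conv}, $g\in\L(T)$. By \eqref{diff}, $\delta_n(f,g)=A_{0,n}v+O(\ep_n^\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(iii) and of the last claim of Theorem \ref{t2}]
Apply Proposition \ref{real} with $\tau=\sigma-1$. By Proposition \ref{smooth}, $\reg(f,g)\geq\sigma$, and the pair is $\sigma$-normalized except for the value of $DH(0)$. We correct this value by a diffeomorphism that is linear near $0$, which does not change $R^ng$ for large $n$. So $\I_\sigma(f,g)$ is the class of $v$. If this class is nonzero, then $\reg(f,g)=\sigma$ by (ii).
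\end{proof}

To prescribe infinitely many invariants at once, we use an argument of Mittag-Leffler type.

\begin{pro}\label{complete}
If $f_j\in\L(T)$ and $\reg(f_j,f_{j+1})\to\infty$, then there is $f\in\L(T)$ with $\reg(f_j,f)\to\infty$.
\end{pro}

\begin{proof}
Passing to a subsequence, we may assume that $h_{f_j,f_{j+1}}\in C^j$ for all $j\geq1$. Successively replace $f_{j+1}$ by $\psi^{-1}f_{j+1}\psi$, where $\psi$ is a $C^\infty$ diffeomorphism close to $h_{f_j,f_{j+1}}$ in $C^j$. This changes no regularity, and it makes $h_{f_j,f_{j+1}}$ as $C^j$-close to the identity as we wish.

Composition and inversion are continuous in each integer class $C^i$. So we can arrange that:
\begin{itemize}
\item the logarithms of the lengths of $f_j$ and $f_{j+1}$ differ by at most $2^{-j}$, and their functions $\phi$ differ by at most $2^{-j}$ in $C^{j-1}$;
\item $\|\log Dh_{f_i,f_{j+1}}-\log Dh_{f_i,f_j}\|_{C^{i-1}}\leq2^{-j}$ for all $i\leq j$.
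\end{itemize}
Then $f_j$ converges to a $C^\infty$ g.i.e.m. $f$. For each $i$, the maps $h_{f_i,f_j}$ converge to a $C^i$ diffeomorphism, which conjugates $f_i$ to $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
For each $\sigma\in\Sigma$, the condition $\reg\geq\sigma$ is an equivalence relation on $\L(T)$. Choose a base point in each class. Put $\I_\sigma(f)=\I_\sigma(f_*,f)$, where $f_*$ is the base point of the class of $f$.

If $\reg(f,g)\geq\sigma$, then $\I_\sigma(g)-\I_\sigma(f)=\I_\sigma(f,g)$ by Theorem \ref{t3}(i). Theorems \ref{t2} and \ref{t3}(ii) now give the formula for $\reg(f,g)$.

Write $\Sigma=\{\sigma_1<\sigma_2<\cdots\}$, and fix a point of $\prod E_\sigma$. By Theorem \ref{t3}(iii) we find successively maps $f_j$ whose first $j$ invariants are the prescribed ones. Then $\reg(f_j,f_{j+1})\geq\sigma_{j+1}$. The map given by Proposition \ref{complete} has all the prescribed invariants.

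Finally, by Theorem \ref{t2}, $f$ and $g$ are $C^r$ conjugate if and only if $\reg(f,g)>r$. Each interval $(j,j+1]$, $j\geq1$, has total multiplicity $2\gen-2+s$.
\end{proof}

\section{Holonomy}

Let $\partial\phi\in\R^s$ be the boundary operator of \cite[Section 3.1]{MMY}. Its component at a marked point is the signed sum of the values of $\phi$ at the endpoints around that point. It is surjective, and it is preserved by the passage to Birkhoff sums over return orbits. We label the marked points consistently at all levels.

Fix an integer $r\geq2$ and take $m>r+1$. For $x=(\xi,\phi)$ put $B(x)=\partial D^{r-1}\phi$. Then
\begin{equation}\label{bd}
B(A_{0,n}v)=\ep_n^{r-1}B(v).
\end{equation}

\begin{lemma}\label{iso}
The map $B$ induces an isomorphism from $E_r$ to $\R^s$.
\end{lemma}

\begin{proof}
The map $B:\F_0\to\R^s$ is onto, since $D^{r-1}\phi$ can be any piecewise affine function. By \eqref{bd}, $\ker B$ is an invariant bundle containing $V_{>r-1}$, and the quotient has only the order $r-1$. By Proposition \ref{spec}, this order has multiplicity $(s+1)-s=1$ in $\ker B$. Since $B(\mathbf e_0^r)=0$, the kernel of $B$ on $W_{r-1}$ is $\R\mathbf e_0^r$. The dimensions agree, so the induced map is an isomorphism.
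\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
We use two facts from \cite[Section 4]{MMY}. Triviality of the holonomy up to order $r$ is invariant under $C^r$ conjugacy. A step of the induction changes the holonomy jets only by conjugation with jets of branches.

Let $\mathbf J(x)\in\R^s$ be the vector of $r$-th derivatives of the holonomy jets of the map with coordinates $x$. It is a smooth function of $\xi$, of $c(x)$, and of the derivatives of $\phi$ of order $<r$ at the endpoints. Its linear part at $x=0$ is $B$.

Let $g\in\L(T)$ have trivial holonomy up to order $r-1$. At a given marked point, the holonomy of $R^ng$ is conjugate to that of $g$. The conjugating jet is an iterate of $g$, from a fixed endpoint to a point of $I^n(g)$, followed by the dilation by $1/|I^n(g)|$. Since $h_{T,g}$ is $C^1$, the derivative of this jet is asymptotic to a positive constant times $1/\ep_n$. Hence the limit
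$$\mathbf j(g)=\lim_{n\to\infty}\ep_n^{1-r}\,\mathbf J(x_n(g))$$
exists. It vanishes if and only if the holonomy of $g$ is trivial up to order $r$.

Now let $(g,g')$ be $r$-normalized. By Lemma \ref{decay} and Proposition \ref{lead},
$$\mathbf J(x_n(g'))-\mathbf J(x_n(g))=B(A_{0,n}v)+o(\ep_n^{r-1}),$$
where $v$ represents $\I_r(g,g')$. With \eqref{bd} this gives
\begin{equation}\label{hol}
\mathbf j(g')-\mathbf j(g)=B\big(\I_r(g,g')\big).
\end{equation}

Suppose that $f$ and $g$ have trivial holonomy and that $\reg(f,g)\geq r$. Normalizing the pair keeps the holonomy trivial. By \eqref{hol} and Lemma \ref{iso}, $\I_r(f,g)=0$, so $\reg(f,g)>r$. Thus $\reg(f,g)$ is never an integer.

Conversely, let $\sigma\in\Sigma\setminus\mathbb Z$, and put $r_0=\lfloor\sigma\rfloor$. Choose $g_{r_0}$ with $\reg(f,g_{r_0})=\sigma$. Its holonomy is trivial up to order $r_0$. Let $r>r_0$, and suppose that $g_{r-1}$ has trivial holonomy up to order $r-1$. By Theorem \ref{t3}(iii), Lemma \ref{iso} and \eqref{hol}, there is $g_r$ with $\reg(g_{r-1},g_r)\geq r$ and $\mathbf j(g_r)=0$. So $g_r$ has trivial holonomy up to order $r$.

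Proposition \ref{complete} gives $g$ with $\reg(g_r,g)\to\infty$. This map has trivial holonomy, and $\reg(f,g)=\sigma$. The value $\infty$ is attained by $g=f$.
\end{proof}

\end{document}
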